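\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathop{\mathbf{E}}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Fbar}{\overline{\F}_p}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PSp}{\mathrm{PSp}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rank}{\operatorname{rank}}
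\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\dist}{\operatorname{dist}}

\title{Which Simple Groups of Bounded Rank\\ Are High-Dimensional Expanders?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Call a family of finite groups \emph{$(d,\lambda)$-expanding} if its members act faithfully, with boundedly many orbits, on $d$-dimensional $\lambda$-spectral high-dimensional expanders of bounded degree.
For $\lambda$ below a constant $\kappa_d>0$, we determine all such families of simple groups of Lie type of bounded rank, leaving aside the Suzuki and Ree groups.
Up to finitely many exceptions, their members are the reductions modulo primes of finitely many algebraic groups over global fields that have rank at least $d$ and are compact at every archimedean place.
In dimension $2$ the classification holds for every $\lambda<1/2$, and this is sharp.

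It follows that the high-dimensional analogue of the Babai--Kantor--Lubotzky conjecture fails in every rank.
For example, as $p$ ranges over the primes, the groups $\PSp_{2n}(p)$ are expanding in dimension $n\ge2$ with $\lambda$ arbitrarily small, while the groups $\PSL_n(p)$ are not expanding even in dimension $2$ for any $\lambda<1/2$.
It also follows that the dimension attained by the constructions of Kaufman--Oppenheim and O'Donnell--Pratt is the largest possible.
\end{abstract}

\section{Introduction}

A central result on expander graphs began as a conjecture of Babai, Kantor, and Lubotzky~\cite{BKL89}:
\begin{theorem}\label{thm:bkl}
\textnormal{(\cite{Kas07,KLN06,BGT11}.)}
For some constants $k$ and $\lambda<1$, every nonabelian finite simple group has a Cayley graph of degree at most $k$ whose random walk has second eigenvalue at most~$\lambda$.
\end{theorem}

O'Donnell and Pratt~\cite{OP22} proposed the corresponding problem for high-dimensional expanders (HDXs): find bounded-degree $\lambda$-spectral HDXs, with $\lambda$ close to $0$, on which a given simple group acts highly symmetrically.
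They treated the Chevalley groups with a fixed root system $\Phi\ne G_2$ of rank at least $2$, over the finite fields of a fixed large characteristic $p$.
Their work extends the type~$A$ construction of Kaufman and Oppenheim~\cite{KO18}, which was preceded by the Ramanujan complexes (see~\cite{LSV05}).
Grave de Peralta and Valentiner-Branth~\cite{GV25} later added $G_2$ by means of Kac--Moody--Steinberg groups, and Caprace and Kassabov~\cite{CK22} showed that some of the latter groups have infinitely many alternating quotients.

The complexes of~\cite{KO18,OP22} have two limitations.
Their dimension is $\rank(\Phi)$, and their degree grows with $p$, whereas Theorem~\ref{thm:bkl} is uniform over all fields.
It is natural to ask whether a better construction could remove either one.
The standard obstruction is Kazhdan's property~(T): links with $\lambda<1/2$ force it on the fundamental group~\cite{BS97,Zuk03}, and this rules out the groups $\PSL_2(q)$.
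But property~(T) cannot rule out much more.
Ershov, Jaikin-Zapirain, and Kassabov~\cite{EJK17} showed that a single group with property~(T) maps onto all simple groups of Lie type of twisted rank at least~$2$.

\subsection{Our goal}

We want a necessary and sufficient condition.
So that the necessary condition has the widest scope, we ask for very little symmetry.

\begin{definition}\label{def:expanding}
A family $\calF$ of finite groups is \emph{$(d,\lambda)$-expanding} if there is a constant $\Delta$ such that each $G\in\calF$ acts faithfully, with at most $\Delta$ orbits of vertices, on a $d$-dimensional $\lambda$-spectral HDX in which every vertex lies in at most $\Delta$ top faces.
\end{definition}
\noindent
This covers Cayley complexes, and it covers the actions sought in~\cite{OP22}, which are transitive on top faces.
The complexes may be weighted, and nothing is assumed about stabilizers.

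We write ${}^a\Phi(q)$ for the simple group with irreducible root system $\Phi$ over $\F_q$, twisted by a diagram automorphism of order $a\in\{1,2,3\}$, and we omit $a$ when it is $1$.
Thus $A_{n-1}(q)=\PSL_n(q)$ and ${}^2A_{n-1}(q)=\mathrm{PSU}_n(q)$.
These are all the simple groups of Lie type other than the Suzuki and Ree groups.
Throughout, \emph{rank} means the rank of $\Phi$.

\begin{definition}
A \emph{definite group} is a simply connected, absolutely almost simple algebraic group $\bH$ over a global field $F$ such that $\bH(F_v)$ is compact for every archimedean place $v$.
Its \emph{reductions} are the finite simple groups $\bH(k_\fp)/\mathrm{center}$, where $k_\fp$ is the residue field of a prime $\fp$ of~$F$.
\end{definition}
\noindent
The reductions are well defined for all but finitely many $\fp$.
Over a function field the compactness condition is empty.
Over a number field it forces $F$ to be totally real.

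\paragraph{Results.}
Our main theorem is the following classification.

\begin{theorem}\label{thm:main}
There are constants $\kappa_2=1/2$ and $\kappa_3,\kappa_4,\ldots\in(0,1/2]$ such that the following holds.
Let $d\ge2$, and let $\calF$ be a family of simple groups ${}^a\Phi(q)$ of bounded rank.
Then these are equivalent:
\begin{enumerate}
\item[\textnormal{(a)}] $\calF$ is $(d,\lambda)$-expanding for some $0<\lambda<\kappa_d$.
\item[\textnormal{(b)}] $\calF$ is $(d,\lambda)$-expanding for every $\lambda>0$, and the actions can be taken to be free.
\item[\textnormal{(c)}] There are finitely many definite groups, each of rank at least $d$, such that all but finitely many members of $\calF$ are among their reductions.
\end{enumerate}
\end{theorem}

The value $\kappa_2=1/2$ is sharp, since the family of \emph{all} nonabelian finite simple groups is $(2,1/2)$-expanding (Proposition~\ref{prop:half}).
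So in dimension $2$ the analogue of Theorem~\ref{thm:bkl} is true at $\lambda=1/2$, and for every smaller $\lambda$ it is false, even after the groups of any bounded rank are discarded.

The rank condition in~(c) comes from a fixed point theorem, which may be of independent interest.

\begin{theorem}\label{thm:fixed}
Let $X$ be a $d$-dimensional $\lambda$-spectral HDX with $d\ge 2$ and $\lambda<\kappa_d$.
Then every simplicial action of $\pi_1(X)$ on a contractible simplicial complex of dimension less than $d$ has a finite orbit.
\end{theorem}

Farb~\cite{Far09} used Helly's theorem to prove results of this kind for groups generated by suitable systems of finite or nilpotent subgroups.
Bader, Bader, Bader, and Sauer~\cite{BBBS26} recently proved his conjecture on lattices in semisimple Lie groups.
Theorem~\ref{thm:fixed} assumes only an eigenvalue bound on links.

\subsection{Our approach}

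Both directions of Theorem~\ref{thm:main} use a \emph{pruning} statement (Proposition~\ref{prop:prune}).
It says that after a small set of faces is deleted from a complex with very good links, a proportionally small further deletion makes all the links good again.
Expander pruning is familiar for graphs (see, e.g.,~\cite{SW19}), and our hierarchy of thresholds is modeled on the ``fat faces'' of Evra and Kaufman~\cite{EK24}.

To construct HDXs, we let an arithmetic subgroup of a definite group act on a Bruhat--Tits building.
Over a number field the quotient is compact, and this is Garland's construction~\cite{Gar73}.
Over a function field the quotient usually has cusps.
These have small volume, so we can cut them off and prune.
This handles all root systems, twists, and characteristics at once.

For the converse, we first show that an expanding family consists of quotients of finitely many groups $\Gamma$, each of which contains the fundamental group of an HDX with finite index.
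We then study the scheme of representations of $\Gamma$.
This is a standard way to analyze finite simple quotients; compare the work of Larsen, Lubotzky, and Marion on triangle groups~\cite{LLM14}.
A fixed point theorem of Wang~\cite{Wan98} and Izeki--Nayatani~\cite{IN05} makes every complex representation of $\Gamma$ unitary, and this produces the definite groups.
Theorem~\ref{thm:fixed}, applied to buildings, bounds their rank from below.

To prove Theorem~\ref{thm:fixed}, we use pruning to pass from Garland's vanishing theorem for $\ell^2$-cohomology to a vanishing theorem for compactly supported cohomology.
The final step, from vanishing to a finite orbit, follows the pattern of~\cite{BS25,BBBS26}, where $L^1$-coefficients are used instead.

\subsection{Example families}

Condition~(c) can be checked by elementary number theory.
Let $W$ denote the Weyl group of $\Phi$.
Recall that $-1\notin W$ exactly when $\Phi$ is $A_n$ with $n\ge2$, $D_n$ with $n$ odd, or $E_6$.

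\begin{corollary}\label{cor:examples}
Let $d\ge2$ and $0<\lambda<\kappa_d$.
\begin{enumerate}
\item For a fixed prime $p$, the family $\{{}^a\Phi(p^f):f\ge1\}$ is $(d,\lambda)$-expanding if and only if $\rank(\Phi)\ge d$.
\item If $\rank(\Phi)\ge d$ and $-1\in W$, then $\{\Phi(p):p\text{ prime}\}$ is $(d,\lambda)$-expanding.
\item Suppose $\rank(\Phi)\ge d$ and $-1\notin W$, and let $b$ be coprime to $m$.
Then $\{\Phi(p):p\text{ prime},\ p\equiv b \bmod m\}$ is $(d,\lambda)$-expanding if and only if $-b$ has even order in $(\Z/m)^\times$.
\item For fixed $f\ge2$, the family $\{\Phi(p^f):p\text{ prime}\}$ is not $(d,\lambda)$-expanding.
\end{enumerate}
The negative statements in items 3 and 4 hold for every $\lambda<1/2$.
\end{corollary}

For instance, the groups $\PSL_3(p)$ with $p\equiv1\bmod4$ act on bounded-degree $2$-dimensional HDXs with $\lambda$ as small as we like.
Those with $p\equiv3\bmod4$ cannot achieve any $\lambda<1/2$.
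Items 1 and 4 show that neither limitation of~\cite{KO18,OP22} can be removed: for small $\lambda$ the dimension cannot exceed the rank, and the degree bound must depend on $p$.

\subsection{Outline}
Section~\ref{sec:prelim} collects what we need about spectral expansion and algebraic groups.
Section~\ref{sec:construct} proves the pruning statement and builds the complexes.
Section~\ref{sec:obstruct} proves Theorem~\ref{thm:fixed} and the necessity of condition~(c).
In Section~\ref{sec:conclude} we assemble the proofs and list the cases that remain open.

\section{Preliminaries}\label{sec:prelim}

``Almost all'' means all but finitely many.
Eigenvalue bounds $\lambda,\gamma$ are always nonnegative.

\subsection{High-dimensional spectral expansion}

A \emph{complex} $X$ is a pure, locally finite simplicial complex, of dimension $d\ge2$ unless stated otherwise, with a positive weight $w$ on each top face.
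It may be infinite.
We write $|\sigma|$ for the number of vertices of a face, and $X[j]$ for the set of ordered faces with $j$ vertices.

For $\sigma\in X[j]$, let $m(\sigma)$ be the sum of $w$ over all extensions of $\sigma$ to an ordered top face.
If $j\le d$ then $m(\sigma)=\sum_v m(\sigma v)$, and we write $v\sim\sigma$ for a vertex drawn with probability $m(\sigma v)/m(\sigma)$.
If $j\le d-1$, the \emph{link graph} $K_\sigma$ has an edge $uv$ of weight $m(\sigma uv)$ for each face $\sigma uv$.
Its random walk operator $A_\sigma$ has stationary distribution $v\sim\sigma$, and we denote the second largest eigenvalue by $\lambda_2(K_\sigma)$.
The face $\sigma$ may be empty when $X$ is finite.
A bound $\lambda_2(K_\sigma)\le\lambda$ means that
\begin{equation}\label{eq:link}
\langle f,A_\sigma f\rangle\le\lambda\|f\|^2+(1-\lambda)(\E f)^2\qquad\text{for all }f.
\end{equation}

\begin{definition}
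A finite complex is a \emph{$\lambda$-spectral HDX} if $\lambda_2(K_\sigma)\le\lambda$ whenever $0\le|\sigma|\le d-1$.
A complex is \emph{locally $\lambda$-spectral} if it is connected and the same bound holds whenever $1\le|\sigma|\le d-1$.
\end{definition}

We give a skeleton of $X$ the weights $m$, which does not change its link graphs.
Hence a $(d,\lambda)$-expanding family is $(d',\lambda)$-expanding for $2\le d'\le d$.
We will use Oppenheim's trickling down theorem:

\begin{theorem}\label{thm:trickle}
\textnormal{(\cite{Opp18}.)}
Suppose that all link graphs of a finite $e$-dimensional complex are connected, including $K_\emptyset$, and that $\lambda_2(K_\sigma)\le\gamma\le1/e$ when $|\sigma|=e-1$.
Then the complex is a $\frac{\gamma}{1-(e-1)\gamma}$-spectral HDX.
\end{theorem}

\subsection{Group actions and Garland's method}

An action of a countable group $H$ on $X$ is \emph{proper} if it preserves $w$ and has finite vertex stabilizers.
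For $j\ge1$, let $\mu_j$ be the measure on $H\backslash X[j]$ that gives the orbit of $\sigma$ the mass $m(\sigma)/|H_\sigma|$.
It is invariant under permuting the $j$ coordinates, and the orbit--stabilizer formula gives
\begin{equation}\label{eq:fubini}
\int\varphi\,d\mu_{j+1}=\int\E_{v\sim\sigma}[\varphi(\sigma v)]\,d\mu_j(\sigma)
\end{equation}
for $H$-invariant $\varphi$ that are nonnegative or integrable.
In particular the total mass $V\in(0,\infty]$ does not depend on $j$; we call it the \emph{volume}.
For an invariant set $S$ of faces, $\mu_j(S)$ is the measure of the set of orderings of its $j$-vertex members.
We let $A_\emptyset f(u)=\E_{v\sim u}f(v)$, which is a self-adjoint contraction of $L^2(\mu_1)$.

The next three facts are known.
We include their short proofs because we need them with weights, and the first two for infinite complexes.

\begin{fact}\label{fact:global}
\textnormal{(Cf.~\cite{Opp18}.)}
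Let $X$ be locally $\lambda$-spectral with $\lambda<1/2$, and let $H$ act properly.
Then $\langle f,A_\emptyset f\rangle\le2\lambda\|f\|^2+(\int f)^2/V$ for all $f\in L^1(\mu_1)\cap L^2(\mu_1)$.
\end{fact}
\begin{proof}
Integrating \eqref{eq:link} over the vertices gives $\langle f,A_\emptyset f\rangle\le\lambda\|f\|^2+(1-\lambda)\|A_\emptyset f\|^2$.
So every $x$ in the spectrum satisfies $(x-1)((1-\lambda)x-\lambda)\ge0$, meaning that $x=1$ or $x\le\lambda/(1-\lambda)\le2\lambda$.
As $X$ is connected, the $1$-eigenspace consists of the constants if $V<\infty$, and it is zero otherwise.
\end{proof}

A \emph{$k$-cochain} is an alternating real function on $X[k+1]$, and $\delta$ is the usual coboundary operator.
In the next fact $H$ is trivial, and $X$ need not be connected.

\begin{fact}\label{fact:garland}
\textnormal{(\cite{Gar73,BS97}.)}
Let $1\le k\le d-1$, and suppose that $\lambda_2(K_\tau)\le\gamma<\frac1{k+1}$ whenever $|\tau|=k$.
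Then every $k$-cocycle in $L^2(\mu_{k+1})$ is the coboundary of a cochain in $L^2(\mu_k)$.
\end{fact}
\begin{proof}
Let $\varphi$ be a square-integrable $k$-cocycle, and put $D\varphi(\tau)=\E_{u\sim\tau}\varphi(\tau u)$.
Expanding the square and using symmetry,
\[
0=\tfrac1{k+2}\|\delta\varphi\|^2=\|\varphi\|^2-(k+1)\int\varphi(\tau u)\varphi(\tau v)\,d\mu_{k+2}(\tau uv).
\]
By \eqref{eq:link} the integral is at most $\gamma\|\varphi\|^2+\|D\varphi\|^2$, so $D$ is bounded below on cocycles.
Now $\delta$ is a bounded operator from square-integrable $(k-1)$-cochains to square-integrable $k$-cocycles, and its adjoint is $\pm(k+1)D$.
An operator whose adjoint is bounded below is onto.
\end{proof}

\begin{fact}\label{fact:hadamard}
\textnormal{(\cite{Wan98,Zuk03,IN05}.)}
Let $X$ be a $\lambda$-spectral HDX with $\lambda<1/2$.
Then every isometric action of $\pi_1(X)$ on a Hilbert space, a Hadamard manifold, or a tree has a fixed point.
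\end{fact}
\begin{proof}
The case of trees follows from that of Hilbert spaces~\cite{Wat82}.
In the other two cases, let $f$ be an equivariant map from the vertices of the universal cover to the space.
Let $\mathcal E(f)$ be the average of $\dist(f(u),f(v))^2$ over the edges of $X$, and let $b(v)$ be the barycenter of $f(u)$ for $u\sim v$.
The inverse exponential map at $b(v)$ is $1$-Lipschitz, preserves distances to $b(v)$, and sends $f(u)$ to a random vector of mean zero.
Applying \eqref{eq:link} to this vector and averaging over $v$ gives
\[
2(1-\lambda)\,\E\dist(f(u),b(v))^2\le\mathcal E(f).
\]
Let $g(v)$ be the midpoint of $f(v)$ and $b(v)$.
By convexity of the metric, $2\dist(g(u),g(v))\le\dist(f(u),b(v))+\dist(b(u),f(v))$.
Hence $\mathcal E(g)\le\mathcal E(f)/(2-2\lambda)$.
Also $\E\dist(f(v),g(v))^2\le\mathcal E(f)$, by Jensen's inequality.
So the iteration $f\mapsto g$ converges to an equivariant map of energy zero, which is constant.
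\end{proof}

\subsection{Algebraic groups and finite groups}

Let $\bH$ be a definite group over $F$ with root system $\Phi$.
The absolute Galois group of $F$ acts on the Dynkin diagram through a finite quotient $\Gal(E/F)$, which acts faithfully.
For almost all $\fp$, the reduction at $\fp$ is ${}^a\Phi(|k_\fp|)$, where $a$ is the order of the Frobenius element of $\fp$ in $\Gal(E/F)$.
Moreover $\bH$ is split at infinitely many places, by Chebotarev's theorem.

\begin{fact}\label{fact:building}
\textnormal{(\cite{Tit79,FH64}.)}
A split, absolutely almost simple group of rank $r$ over a nonarchimedean local field acts on its Bruhat--Tits building, a contractible simplicial complex of dimension $r$, with compact stabilizers.
If $r\ge2$ and the residue field has $Q$ elements, then with unit weights all link graphs of nonempty faces are connected, and $\lambda_2(K_\sigma)\le\sqrt{3Q}/(Q+1)$ when $|\sigma|=r-1$.
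\end{fact}

\begin{fact}\label{fact:lattice}
\textnormal{(Reduction theory and strong approximation; see~\cite{Mar91,Pra77}.)}
Let $\bH\le\GL_n$ be a definite group that is split at the finite place $v$.
Let $\Gamma\le\bH(F)$ consist of the matrices that are integral at all other finite places.
Then $\Gamma$ is a lattice in $\bH(F_v)$, so it acts properly on the building with finite volume.
Each congruence subgroup of $\Gamma$ maps onto $\bH(k_\fp)$ for almost all $\fp$.
\end{fact}

Let $\bG=\bG_\Phi$ be the adjoint Chevalley group scheme of type $\Phi$ over $\Z$.
The adjoint representation $\Ad$ embeds it in $\GL_N$, where $N=\dim\bG$.
Each group ${}^a\Phi(p^f)$ is a subgroup of $\bG(\Fbar)$.
When $p>N$, this subgroup acts irreducibly on $\Fbar^{\,N}$, by Steinberg's restriction theorem~\cite{Ste63}.

\begin{theorem}\label{thm:weisfeiler}
\textnormal{(\cite{Vin71,Wei84}; see also~\cite{Pin00}.)}
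Let $L$ be a number field and let $\Lambda\le\bG(L)$ be finitely generated and Zariski dense.
Let $F\subseteq L$ be the field generated by the numbers $\tr\Ad(g)$ for $g\in\Lambda$.
Then there is an adjoint group $\bH'$ over $F$, and an isomorphism $\bG\cong\bH'$ over a finite extension of $L$, that carries $\Lambda$ into $\bH'(F)$.
For almost all primes $\fp$ of $F$, the image of $\Lambda$ in $\bH'(k_\fp)$ contains the commutator subgroup.
\end{theorem}
\noindent
For almost all $\fp$, this commutator subgroup is $\bH(k_\fp)/\mathrm{center}$, where $\bH$ is the simply connected cover of $\bH'$.

\begin{theorem}\label{thm:LP}
\textnormal{(\cite[Thm.~0.2]{LP11}.)}
For each $N$ there is $J$ such that every finite group $P\le\GL_N(\Fbar)$ has normal subgroups $P_3\le P_2\le P_1$ with the following properties: $[P:P_1]\le J$; $P_1/P_2$ is a direct product of simple groups of Lie type; $P_2/P_3$ is abelian; and $P_3$ is a $p$-group.
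\end{theorem}
\noindent
Note that $P_2$ is triangularizable.
Indeed, $P_3$ has a nonzero fixed space, on which $P_2/P_3$ has a common eigenvector, and we may pass to the quotient by that vector and repeat.

\section{The Construction}\label{sec:construct}

\subsection{Pruning}

We begin with a mixing lemma that needs only a one-sided eigenvalue bound.

\begin{lemma}\label{lem:mix}
Let $A$ be a self-adjoint, positivity-preserving operator on a measure space of total mass $V\in(0,\infty]$.
Suppose that $\langle f,Af\rangle\le\eta\|f\|^2+(\int f)^2/V$ for all $f\in L^1\cap L^2$, where $0\le \eta\le1$.
If $T,S$ have finite measures $t,s$, and $s\le\theta V$, then
\[
\langle1_T,A1_S\rangle\le3\theta t+3\eta s/\theta.
\]
\end{lemma}
\begin{proof}
For $c>0$ and $f=c1_T+c^{-1}1_S$ we have
\[
\langle1_T,A1_S\rangle\le\tfrac12\langle f,Af\rangle\le c^2(\eta t+t^2/V)+c^{-2}(\eta s+s^2/V).
\]
Optimize over $c$, and use $(\eta+t/V)(\eta+s/V)\le3\eta+ts/V^2$.
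This gives the bound $2ts/V+2\sqrt{3\eta ts}$.
The first term is at most $2\theta t$, and the second is at most $\theta t+3\eta s/\theta$.
\end{proof}

\begin{proposition}\label{prop:prune}
For all $d\ge2$ and $\gamma>0$ there are $\lambda,\varepsilon>0$ such that the following holds.
Let $H$ act properly, with volume $V$, on a locally $\lambda$-spectral complex $X$ of dimension $d$.
Let $B$ be an invariant set of top faces whose measure $b=\mu_{d+1}(B)$ is finite and at most $\varepsilon V$.
Then $X$ has an invariant pure $d$-dimensional subcomplex $Y$, containing no member of $B$, such that:
\begin{enumerate}
\item The top faces outside $Y$ have measure at most $b/\varepsilon$.
\item With the weights $w$ restricted to $Y$, every $\sigma\in Y$ with $1\le|\sigma|\le d-1$ has $\lambda_2(K_\sigma)\le\gamma$ in $Y$.
\item If $V<\infty$, then $H'\backslash Y$ is connected for every subgroup $H'\le H$ of finite index.
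\end{enumerate}
\end{proposition}
\begin{proof}
Put $\theta=\theta_d=\min(\gamma,1/d)/6$, and $\theta_{j-1}=\theta_j/(6j)$ for $j=d,\dots,1$.
Then put
\[
M=6d/\theta_0,\qquad C=2^{d+2}M^d,\qquad\eta=1/(dMC),\qquad\lambda=\eta/2,\qquad\varepsilon=\theta_0/C.
\]
By \eqref{eq:link} and Fact~\ref{fact:global}, Lemma~\ref{lem:mix} applies with this $\eta$ to every $A_\tau$, including $A_\emptyset$.

\paragraph{The deletion process.}
We define invariant sets $D_0\subseteq D_1\subseteq\cdots$ of deleted faces, each closed under passing to larger faces.
Start with $D_0=B$.
A face $\sigma\notin D_t$ with $1\le|\sigma|\le d$ is \emph{overloaded at time $t$} if
\[
\Pr_{v\sim\sigma}[\sigma v\in D_t]>\theta_{|\sigma|}.
\]
Obtain $D_{t+1}$ by adding to $D_t$ every face that contains an overloaded face.
Call a face \emph{primary at time $t$} if it is inclusion-minimal among the faces overloaded at time $t$.
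Every member of $D_t$ either lies in $B$ or contains a face that was primary before time $t$.

Let $n_t=\mu_{d+1}(D_t)$.
By upward closure, $\mu_j(D_t)\le n_t$ for all $j$.
By Markov's inequality, the $j$-vertex faces overloaded at time $t$ have measure at most $n_t/\theta_j$.
Hence every $n_t$ is finite.

\paragraph{The main estimate.}
We prove by induction on $\ell$ that $n_\ell\le Cb$.
The case $\ell=0$ is clear.
Fix $\ell\ge1$ and write $n=n_\ell$.
For $1\le j\le d$, let $P_j$ be the set of $j$-vertex faces that are primary at some time $t<\ell$, and let $P_{d+1}=B$.
Write $p_j=\mu_j(P_j)$, so that $p_j\le n$.

Fix $j\le d$.
For a face $\tau$ with $j-1$ vertices, let $T_\tau=\{u:\tau u\in P_j\}$.
If $T_\tau$ is empty, let $S_\tau$ be empty.
Otherwise let $t(\tau)$ be the last time before $\ell$ at which some face $\tau u$ is primary, and let
\[
S_\tau=\{v:\tau v\in D_{t(\tau)}\}.
\]
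These sets are small.
If $j\ge2$, then at time $t(\tau)$ the face $\tau$ is neither deleted nor overloaded, so $\Pr_{v\sim\tau}[v\in S_\tau]\le\theta_{j-1}$.
If $j=1$, the inductive hypothesis gives $\mu_1(S_\emptyset)\le Cb\le\theta_0V$.

Suppose that $\sigma\in P_j$ is primary at time $t$ and that $\sigma v\in D_t$.
Then $\sigma v$ contains a face $\rho$ that lies in $B$ or was primary before time $t$.
Since $\sigma\notin D_t$, we have $v\in\rho$.
So either $\rho=\sigma v$, which puts $\sigma v$ in $P_{j+1}$, or else $\rho\subseteq(\sigma\setminus u)v$ for some $u\in\sigma$.
In the second case $v\in S_{\sigma\setminus u}$, because $t\le t(\sigma\setminus u)$.
Therefore
\[
\theta_j<\Pr_{v\sim\sigma}[\sigma v\in P_{j+1}]+\sum_{u\in\sigma}\Pr_{v\sim\sigma}[v\in S_{\sigma\setminus u}].
\]
Integrating over $\sigma\in P_j$, and using \eqref{eq:fubini} and symmetry, we get
\[
\theta_jp_j\le p_{j+1}+j\int\langle1_{T_\tau},A_\tau1_{S_\tau}\rangle\,d\mu_{j-1}(\tau).
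\]
(For $j=1$ the integral stands for the single term $\tau=\emptyset$.)
The measures of the sets $T_\tau$ integrate to $p_j$, and those of the sets $S_\tau$ integrate to at most $n$.
So Lemma~\ref{lem:mix} gives
\[
\theta_jp_j\le p_{j+1}+3j\theta_{j-1}p_j+3j\eta n/\theta_{j-1}.
\]
As $3j\theta_{j-1}=\theta_j/2$, it follows that $p_j\le Mp_{j+1}+M^2\eta n$.
Downward induction from $p_{d+1}=b$ yields $p_j\le M^d(b+dM\eta n)$ for all $j$.
Every top face in $D_\ell$ contains a member of some $P_j$, and hence
\[
n\le\sum_{j=1}^{d+1}\binom{d+1}{j}p_j\le\frac C2\,(b+dM\eta n)=\frac{Cb}2+\frac n2.
\]
Since $n$ is finite, $n\le Cb$, as claimed.

\paragraph{The surviving complex.}
Let $Y$ consist of the faces that are never deleted.
Item~1 follows from the main estimate, and $Y$ has a top face because $Cb<V$.
By local finiteness,
\begin{equation}\label{eq:robust}
\Pr_{v\sim\sigma}[\sigma v\in Y]\ge1-\theta\qquad\text{for all }\sigma\in Y\text{ with }1\le|\sigma|\le d,
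\end{equation}
where the probability is computed in $X$.
In particular $Y$ is pure.

Suppose that the link graph in $Y$ of some nonempty face $\tau$ were disconnected.
Then some component $U$ would have probability $u\in(0,1/2]$ under the distribution $v\sim\tau$ of $X$.
By \eqref{eq:robust} and \eqref{eq:link},
\[
(1-\theta)u\le\langle1_U,A_\tau1_U\rangle\le(\eta+1/2)u,
\]
which is false.
The same argument, using Fact~\ref{fact:global} for the group $H'$, proves item~3.

Finally let $\tau\in Y$ have $d-1$ vertices.
Its link graph in $Y$ is a weighted subgraph of its link graph in $X$, and by \eqref{eq:robust} each surviving vertex keeps at least a $1-\theta$ fraction of its weighted degree.
Let $f$ be a function on the surviving vertices, extended by zero, with $\E_{v\sim\tau}f(v)=0$ in $X$.
The deleted edges change $\langle f,A_\tau f\rangle$ by at most $\theta\|f\|^2$, and the loss of degree multiplies $\|f\|^2$ by at least $1-\theta$.
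So the Rayleigh quotient of $f$ in the subgraph is at most $(\lambda+\theta)/(1-\theta)\le3\theta$.
Such $f$ form a subspace of codimension at most $1$, so $\lambda_2(K_\tau)\le3\theta$ in $Y$.
Applying Theorem~\ref{thm:trickle} to the vertex links of $Y$ bounds all their link graphs by $6\theta\le\gamma$.
This proves item~2.
\end{proof}

\subsection{Truncating buildings}

\begin{theorem}\label{thm:construct}
Let $\bH$ be a definite group of rank $r\ge2$, and let $0<\lambda<1$.
There is a finite $r$-dimensional complex $X_0$ with unit weights such that, for almost all $\fp$, the reduction of $\bH$ at $\fp$ is the deck group of a regular cover $X_\fp\to X_0$ that is a $\lambda$-spectral HDX.
\end{theorem}
\begin{proof}
Let $\lambda'$ and $\varepsilon$ be given by Proposition~\ref{prop:prune} for dimension $r$ and $\gamma=\lambda/2$.
Choose a finite place $v$ at which $\bH$ is split and whose residue field is large.
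By Fact~\ref{fact:building} and Theorem~\ref{thm:trickle}, the building $X$ of $\bH(F_v)$ is then locally $\lambda'$-spectral.
The lattice $\Gamma$ of Fact~\ref{fact:lattice} acts on $X$ properly, with volume $V<\infty$.
Hence there are finitely many $\Gamma$-orbits of top faces whose complement $B$ has measure at most $\varepsilon V$.
Let $Y$ be the subcomplex given by Proposition~\ref{prop:prune}.
It is pure and avoids $B$, so $\Gamma$ has finitely many orbits on its vertices.

Fix representatives of these orbits.
Only finitely many nontrivial elements of $\Gamma$ move some representative a distance of at most $3$ in the $1$-skeleton.
Choose a principal congruence subgroup $\Gamma_0$ that contains none of them.
Since $\Gamma_0$ is normal in $\Gamma$, each of its nontrivial elements moves every vertex of $Y$ a distance of at least $4$.
Thus $X_0=\Gamma_0\backslash Y$ is a finite simplicial complex with the same vertex links as $Y$.

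For almost all $\fp$, the group $\Gamma_0$ maps onto the reduction $G$ of $\bH$ at $\fp$.
Let $\Gamma_\fp$ be the kernel, and let $X_\fp=\Gamma_\fp\backslash Y$.
This is a regular cover of $X_0$ with deck group $G$.
It is connected by item~3 of Proposition~\ref{prop:prune}, and hence locally $\lambda/2$-spectral by item~2.
By Fact~\ref{fact:global} it is a $\lambda$-spectral HDX.
\end{proof}

In a fixed characteristic, every type of group arises as a reduction.

\begin{lemma}\label{lem:functionfield}
Fix $p$, $\Phi$, and $a$.
There is a definite group with root system $\Phi$ whose reductions include ${}^a\Phi(p^f)$ for almost all $f$.
\end{lemma}
\begin{proof}
Let $E=\F_p(x)$.
Let $F$ be the fixed field of $x\mapsto x$, $x\mapsto1-x$, or $x\mapsto1/(1-x)$, for $a=1,2,3$ respectively.
Then $E/F$ is cyclic of degree $a$, and both fields have constant field $\F_p$.
By Chebotarev's theorem for function fields, for all large $f$ there is a prime of $F$ of degree $f$ whose Frobenius element generates $\Gal(E/F)$.
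Take the quasi-split simply connected group over $F$ for which $\Gal(E/F)$ acts on the diagram through the given automorphism of order $a$.
\end{proof}

\subsection{The case $\lambda=1/2$}

For the sharpness of $\kappa_2$ we use a small version of the product constructions of Liu--Mohanty--Yang~\cite{LMY20} and Golowich~\cite{Gol21}.

\begin{proposition}\label{prop:half}
The family of all nonabelian finite simple groups is $(2,1/2)$-expanding.
\end{proposition}
\begin{proof}
Take a bounded power of the lazy walk on the graph of Theorem~\ref{thm:bkl}, and discard the loops.
This gives a weighted Cayley graph of $G$, of bounded degree, whose walk $A$ has $\lambda_2\le1/4$.
Take $G\times\{0,1,2\}$ as the vertex set.
Include the triangle $\{(x_0,0),(x_1,1),(x_2,2)\}$ whenever two of the $x_i$ equal some $u$ and the third is a neighbor $v$ of $u$, and give it the weight of the edge $uv$.
The group $G$ acts freely, with three orbits of vertices.

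The link of $(u,i)$ is the bipartite double of a walk on $u$ and its neighbors.
That walk moves from $u$ to a random neighbor, and from a neighbor it either stays put or returns to $u$, with equal probability.
Its nontrivial eigenvalues are $\pm1/2$, so the link has $\lambda_2\le1/2$.
The walk on the $1$-skeleton is the tensor product of $\frac13I+\frac23A$ with the walk on a triangle, so it also has $\lambda_2\le1/2$.
\end{proof}

\section{The Obstruction}\label{sec:obstruct}

\subsection{Fixed points in low dimension}

Put $\kappa_2=1/2$.
For $d\ge3$, let $\kappa_d$ be the smaller of $1/(2d)$ and the value of $\lambda$ given by Proposition~\ref{prop:prune} for $\gamma=1/(2d)$.

\begin{proposition}\label{prop:compact}
Let $d\ge3$, and let $Z$ be an infinite connected cover of a $d$-dimensional $\kappa_d$-spectral HDX.
Then the compactly supported cohomology $H^k_c(Z;\R)$ vanishes for $0\le k\le d-1$.
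\end{proposition}
\begin{proof}
The case $k=0$ is clear.
Let $\alpha$ be a finitely supported $k$-cocycle, where $1\le k\le d-1$.
The lifted weights are bounded above and below, so on $Z$ and on its pure $d$-dimensional subcomplexes, square-integrable means square-summable.
By Fact~\ref{fact:garland} we have $\alpha=\delta f$ for a square-summable $f$.

Let $B$ be the finite set of top faces that contain a face in the support of $\alpha$.
Apply Proposition~\ref{prop:prune} with $H$ trivial and $V=\infty$.
The resulting subcomplex $Y$ omits only finitely many faces of $Z$.
Since $Y$ is pure and avoids $B$, the cochain $\alpha$ vanishes on it.
Thus $f|_Y$ is a square-summable $(k-1)$-cocycle on $Y$.

If $k\ge2$, then Fact~\ref{fact:garland} applied to $Y$ gives $f|_Y=\delta g$.
Extend $g$ by zero to $Z$.
Then $f-\delta g$ vanishes on $Y$, so it is finitely supported, and its coboundary is $\alpha$.

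If $k=1$, then $f$ is constant on each component of $Y$, so it is zero on the infinite components.
As $Z$ is connected and locally finite, $Y$ has only finitely many components.
Hence $f$ itself is finitely supported.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fixed}]
For $d=2$ this follows from the case of trees in Fact~\ref{fact:hadamard}.
Let $d\ge3$, and suppose that $\Pi=\pi_1(X)$ acts without finite orbits on a contractible complex of dimension $r<d$.
After barycentric subdivision, each real chain group $C_i$ of that complex is a direct sum of permutation modules $\R[\Pi/H]$, where the subgroups $H$ have infinite index.

Regard these modules as local coefficient systems on $X$.
A cochain on $X$ with coefficients in $\R[\Pi/H]$ is the same thing as a finitely supported real cochain on the cover corresponding to $H$.
Since $X$ is finite, its cohomology commutes with direct sums of coefficients.
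Proposition~\ref{prop:compact} therefore gives $H^i(X;C_i)=0$ for $0\le i\le r$.

By contractibility there are exact sequences $0\to Z_i\to C_i\to Z_{i-1}\to0$ for $0\le i\le r$, with $Z_{-1}=\R$ and $Z_r=0$.
Each connecting map $H^i(X;Z_{i-1})\to H^{i+1}(X;Z_i)$ is then injective.
Their composition embeds $H^0(X;\R)=\R$ in $H^{r+1}(X;Z_r)=0$, a contradiction.
\end{proof}

We will use the two fixed point theorems in the following form.

\begin{corollary}\label{cor:bounded}
Let $X$ be a $d$-dimensional $\lambda$-spectral HDX with $\lambda<\kappa_d$, and let $\Gamma$ contain $\pi_1(X)$ with finite index.
Then:
\begin{enumerate}
\item[\textnormal{(P1)}] Every homomorphism $\Gamma\to\GL_N(\C)$ has bounded image.
\item[\textnormal{(P2)}] If $k$ is a nonarchimedean local field and $\rank(\Phi)<d$, then every homomorphism $\Gamma\to\bG_\Phi(k)$ has bounded image.
\end{enumerate}
\end{corollary}
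\begin{proof}
For (P1), apply Fact~\ref{fact:hadamard} to the symmetric space $\GL_N(\C)/\mathrm U(N)$.
For (P2), apply Theorem~\ref{thm:fixed} to the building of $\bG_\Phi(k)$.
In both cases a finite-index subgroup of $\Gamma$ fixes a point, and point stabilizers are compact.
\end{proof}

\subsection{Finitely many covering groups}

Definition~\ref{def:expanding} says nothing about stabilizers.
In bounded rank they turn out to be bounded automatically.

\begin{lemma}\label{lem:stab}
Let $G\le\GL_N(\Fbar)$ be a nonabelian finite simple group.
Suppose that $G$ acts faithfully, with at most $\Delta$ orbits of vertices, on a finite connected graph of maximum degree at most $\Delta$.
Then the orders of the vertex stabilizers are bounded in terms of $N$ and $\Delta$ alone.
\end{lemma}
\begin{proof}
We use the following observation twice.
Suppose we are given triangularizable subgroups $U_k(v)\le G$, for all vertices $v$ and all $k\ge1$, such that $U_k(gv)=gU_k(v)g^{-1}$, and such that $U_{k+1}(v)\le U_k(u)$ whenever $u$ is equal or adjacent to $v$.
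Then $U_{k_0}(v)=1$ for all $v$, where $k_0=\Delta N^2$.

To see this, let $\mathcal A_k(v)$ be the matrix algebra spanned by $U_k(v)$.
The sum of $\dim\mathcal A_k(v)$ over orbit representatives is nonincreasing in $k$ and lies between $1$ and $k_0$.
So for some $k\le k_0$ we have $\mathcal A_{k+1}(v)=\mathcal A_k(v)$ for all $v$.
Then $\mathcal A_k(v)\subseteq\mathcal A_k(u)$ for all adjacent $u,v$, and by connectivity $\mathcal A_k(v)$ does not depend on $v$.
The groups $U_k(v)$ generate a normal subgroup of $G$ that lies in this triangularizable algebra.
That subgroup is solvable, and hence trivial.

Let $G_v^{[k]}$ be the pointwise stabilizer of the ball of radius $k$ about $v$.
Write $O_p$ for the largest normal $p$-subgroup.
If $k\ge1$ and $u$ is equal or adjacent to $v$, then $G_v^{[k+1]}\le G_u^{[k]}\le G_v$, and $G_v^{[k+1]}$ is normal in $G_v$.
So the observation applies to $U_k(v)=O_p(G_v^{[k]})$.
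It follows that $O_p(G_v)$ meets $G_v^{[k_0]}$ trivially, and therefore $|O_p(G_v)|$ is bounded.

Next, each quotient $G_v^{[k]}/G_v^{[k+1]}$ embeds in a power of $\mathrm{Sym}(\Delta)$, and $G_v^{[k]}=1$ for large $k$.
So the composition factors of $G_v$ have order at most $\Delta!$.
Apply Theorem~\ref{thm:LP} to $P=G_v$, and put $e=J!\,(\Delta!)!$.
For each $g\in G_v$, the element $g^e$ lies in the triangularizable subgroup $P_2$, and it fixes every neighbor of $v$.
So the observation applies to $U_k(v)=\langle g^{e^k}:g\in G_v\rangle$.
Thus $G_v$ has exponent dividing $e'=e^{k_0}$.

Finally, $G_v/O_p(G_v)$ acts faithfully on the direct sum of the composition factors of $\Fbar^{\,N}$.
On each factor the trace takes at most $(e')^N$ values.
By Burnside's theorem the image of $G_v$ contains a basis of the matrix algebra of that factor, and an element is determined by its traces against this basis.
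So each image has order at most $(e')^{N^3}$, and $|G_v/O_p(G_v)|$ is bounded too.
\end{proof}

\begin{proposition}\label{prop:mother}
Let $\calF$ be a $(d,\lambda)$-expanding family of simple groups ${}^a\Phi(q)$ of bounded rank, where $\lambda<\kappa_d$.
Then there are finitely many finitely generated groups, each satisfying \textnormal{(P1)} and \textnormal{(P2)}, such that every member of $\calF$ is a quotient of one of them.
\end{proposition}
\begin{proof}
Let $G\in\calF$ act on $X$ as in Definition~\ref{def:expanding}.
Let $\Gamma$ be the group of automorphisms of the universal cover $\widetilde X$ that lie over elements of $G$.
Then $\Gamma/\pi_1(X)\cong G$, so $\Gamma$ satisfies (P1) and (P2) by Corollary~\ref{cor:bounded}.
It remains to show that $\Gamma$ has only finitely many possible isomorphism types.

The group $\Gamma$ has at most $\Delta$ orbits of vertices.
Its vertex stabilizers are isomorphic to those of $G$, so they have bounded order by Lemma~\ref{lem:stab}.
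Choose a connected set of orbit representatives, and let $U$ be the union of their open stars.
The set $S=\{g\in\Gamma:gU\cap U\ne\emptyset\}$ then has bounded size.
Now $U$ is open and path connected, and its translates cover the simply connected space $\widetilde X$.
By Macbeath's theorem~\cite[Thm.~I.8.10]{BH99}, $\Gamma$ has a presentation with generators $S$ and relations of the form $s_1s_2=s_3$.
There are only finitely many such presentations.
\end{proof}

\subsection{Simple quotients}

\begin{proposition}\label{prop:quotients}
Let $\Gamma$ be a finitely generated group satisfying \textnormal{(P1)} and \textnormal{(P2)}, and fix $\Phi$.
Let $\mathcal Q$ be the set of simple groups ${}^a\Phi(q)$ that are quotients of $\Gamma$.
\begin{enumerate}
\item If $\mathcal Q$ is infinite, then $\rank(\Phi)\ge d$.
\item There are a finite set $\Sigma$ of primes, and finitely many definite groups with root system $\Phi$, whose reductions include every member of $\mathcal Q$ of characteristic outside $\Sigma$.
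\end{enumerate}
\end{proposition}
\begin{proof}
Let $\bG=\bG_\Phi\le\GL_N$.
Homomorphisms from $\Gamma$ to $\bG$ are parameterized by a finitely generated commutative ring $R$, which carries a universal homomorphism $\rho\colon\Gamma\to\bG(R)$.
Each $G\in\mathcal Q$ of characteristic $p$ is the image of the specialization $\rho_x$ along some ring homomorphism $x\colon R\to\Fbar$.

\paragraph{Step 1: A single characteristic.}
Suppose that infinitely many members of $\mathcal Q$ have the same characteristic $p$.
The ring $R/pR$ has finitely many minimal primes.
So infinitely many of the corresponding maps $x$ factor through one quotient domain $R'$ of characteristic $p$.
Consider the coefficients in $R'$ of the characteristic polynomials of the matrices $\Ad\rho(g)$, for $g\in\Gamma$.

We claim that some coefficient is transcendental over $\F_p$.
Otherwise they all lie in one finite subfield of $R'$.
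Then, as $x$ varies, there are only finitely many possibilities for the function sending $g$ to the characteristic polynomial of $\Ad\rho_x(g)$.
When the image of $\rho_x$ is a nonabelian simple group, this function determines the kernel: it is the largest normal subgroup of $\Gamma$ all of whose elements act unipotently.
So only finitely many groups $G$ would arise, a contradiction.

Let $c$ be a transcendental coefficient.
The local field $\F_p((1/c))$ has infinite transcendence degree over $\F_p(c)$.
Hence the fraction field of $R'$ embeds, over $\F_p(c)$, in a finite extension $k$ of this local field.
Since $|c|>1$, the resulting homomorphism $\Gamma\to\bG(k)$ is unbounded.
By (P2), $\rank(\Phi)\ge d$.

\paragraph{Step 2: Lifting to characteristic zero.}
Every $x$ factors through $R/P$ for one of the finitely many minimal primes $P$ of $R$.
If the members of $\mathcal Q$ arising from $P$ have only finitely many characteristics, put these characteristics in $\Sigma$.
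Now fix a $P$ for which infinitely many characteristics occur.
Then $R'=R/P$ is a domain of characteristic zero.
For the rest of the proof we enlarge $\Sigma$ by finitely many primes whenever needed, beginning with the primes $p\le N$.

Each trace $t_g=\tr\Ad\rho(g)\in R'$ is algebraic over $\Q$.
Otherwise some embedding $R'\to\C$ would have $|t_g|>N$, contradicting (P1).
Choose a homomorphism from $R'$ to a number field $L$, and let $\rho_0\colon\Gamma\to\bG(L)$ be the specialization.
This homomorphism is injective on the subring $O=\Z[t_g:g\in\Gamma]$, because $O\otimes\Q$ is a field.
So we may regard $O$ as a subring of $L$, with $\tr\Ad\rho_0(g)=t_g$.
Since $\Gamma$ is finitely generated, $\Lambda=\rho_0(\Gamma)$ is integral away from finitely many primes, which we put in $\Sigma$.

Let $G\in\mathcal Q$ arise from $x\colon R'\to\Fbar$, where $p\notin\Sigma$.
The map $x|_O$ extends to a place of $L$, given by a prime $\mathfrak P$ above $p$.
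The representations $\Ad\rho_x$ and $\Ad\rho_0\bmod\mathfrak P$ have the same traces, and the first is irreducible over $\Fbar$.
As $p>N$, they are isomorphic, by the Brauer--Nesbitt theorem.
Thus
\begin{equation}\label{eq:reduction}
G\cong\Lambda\bmod\mathfrak P.
\end{equation}
This shows that $\Ad\Lambda$ is absolutely irreducible.
It also shows that $\Lambda$ is infinite, since infinitely many $G$ occur.
The Lie algebra of the Zariski closure of $\Lambda$ is then a nonzero invariant subspace, so $\Lambda$ is Zariski dense in $\bG$.

Let $F$ and $\bH'$ be as in Theorem~\ref{thm:weisfeiler}, and let $\bH$ be the simply connected cover of $\bH'$.
Put $\fp=\mathfrak P\cap F$.
After enlarging $\Sigma$, \eqref{eq:reduction} identifies $G$ with a subgroup of $\bH'(k_\fp)$ that contains the commutator subgroup.
Since $G$ is simple, it equals this commutator subgroup.
That is, $G\cong\bH(k_\fp)/\mathrm{center}$.

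\paragraph{Step 3: The group $\bH$ is definite.}
Fix an embedding $F\to\C$, and use it to regard $\Lambda$ as a subgroup of $\bH'(\C)$.
By (P1), its closure is an infinite compact Lie group.
Let $\mathfrak u\ne0$ be the Lie algebra of this closure.
By irreducibility, $\mathfrak u+i\mathfrak u$ is the whole Lie algebra of $\bH'(\C)$.
Also $\mathfrak u\cap i\mathfrak u=0$, since an element of the intersection acts in the adjoint representation by an operator that is both Hermitian and skew-Hermitian.
So $\mathfrak u$ is a compact real form, and it is preserved by $\Ad\Lambda$.

It follows that all the traces $t_g$ are real, so the embedding of $F$ is real.
The closure of $\Lambda$ therefore lies in $\bH'(\R)$, and comparing dimensions shows that $\mathfrak u$ is the Lie algebra of $\bH'(\R)$.
Hence $\bH'(\R)$ and $\bH(\R)$ are compact.
This proves item~2.

\paragraph{Step 4: The rank.}
The infinite group $\Lambda\le\GL_N(L)$ is integral at almost all places, and it is bounded at the archimedean places by (P1).
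If it were bounded at every place, it would be finite.
So it is unbounded in $\bG(L_v)$ for some finite place $v$, and (P2) gives $\rank(\Phi)\ge d$.

If $\mathcal Q$ is infinite, then either Step~1 applies or there is a prime $P$ as in Step~2.
This proves item~1.
\end{proof}

\section{Concluding}\label{sec:conclude}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
It is clear that (b) implies (a).

Assume (a).
By Proposition~\ref{prop:mother}, $\calF$ is contained in finitely many sets $\mathcal Q$ as in Proposition~\ref{prop:quotients}.
Discard those that are finite.
The others have $\rank(\Phi)\ge d$.
Their members of characteristic outside $\Sigma$ are reductions of finitely many definite groups with root system $\Phi$.
By Lemma~\ref{lem:functionfield}, so are almost all their members of characteristic in $\Sigma$.
This gives (c).

Assume (c), and let $0<\lambda<1$.
For each of the definite groups, take the $d$-skeleta of the complexes $X_\fp$ of Theorem~\ref{thm:construct}.
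The actions on them are free, and their degrees and numbers of orbits are bounded in terms of $X_0$.
Each of the finitely many remaining groups $G$ acts freely on the complete $(d+1)$-partite complex whose parts are copies of $G$, which is a $0$-spectral HDX.
This gives (b).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:examples}]
We use the standard fact that a sufficiently large group ${}^a\Phi(q)$ determines $a$, $\Phi$, and $q$, apart from the isomorphisms $B_n(2^f)\cong C_n(2^f)$.
Item~1 then follows from Theorem~\ref{thm:main} and Lemma~\ref{lem:functionfield}.

Let $E$ be a CM field, that is, a totally imaginary quadratic extension of a totally real number field $F$.
Twisting the split simply connected group of type $\Phi$ by the Chevalley involution along $E/F$ gives a definite group $\bH_E$.
It acts trivially on the diagram if $-1\in W$, and through $\Gal(E/F)$ otherwise.
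Taking $E=\Q(i)$ proves item~2.

For item~3, first suppose that $-b$ has even order modulo $m$.
Let $g\in(\Z/4m)^\times=\Gal(\Q(\zeta_{4m})/\Q)$ be any lift of $b$.
If $g^k=-1$, then $k$ is odd (reduce modulo $4$) and $(-b)^k=1$, which is impossible.
So complex conjugation is not a power of $g$, and the fixed field $E$ of $g$ is a CM field.
Every prime $p\equiv g\bmod4m$ splits completely in $E$.
Hence $\Phi(p)$ is a reduction of $\bH_E$ for almost all such $p$.
There are finitely many lifts $g$, so condition (c) holds.

For the negative statements, passing to $2$-skeleta lets us assume that $d=2$ and $\lambda<1/2$.
Suppose that condition (c) holds.
A definite group over a function field has reductions in only one characteristic.
So almost all members of the family are reductions of groups $\bH_1,\dots,\bH_s$ with root system $\Phi$, defined over totally real fields $F_1,\dots,F_s$.
Infinitely many primes $p$ split completely in every $F_i$, and for these $p$ all residue fields are $\F_p$.
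This proves item~4.

Finally, suppose that $-1\notin W$ and that $-b$ has odd order.
On the diagram of a compact real form, complex conjugation acts by the opposition involution, which is nontrivial here.
So $\bH_i$ acts on its diagram through $\Gal(E_i/F_i)$ for a CM field $E_i$.
For large $p$, the group $\Phi(p)$ can be a reduction of $\bH_i$ only if $E_i$ has a prime with residue field $\F_p$.

Let $L$ be a Galois CM field containing $\zeta_m$ and all the $E_i$.
Complex conjugation $c$ is central in $\Gal(L/\Q)$.
Choose $h\in\Gal(L/\Q)$ of odd order that acts on $\zeta_m$ as $-b$, and put $g=ch$.
By Chebotarev's theorem, infinitely many primes $p$ have Frobenius element $g$, and they all satisfy $p\equiv b\bmod m$.
For such a $p$, a prime of $E_i$ with residue field $\F_p$ would give an embedding $E_i\to L$ fixed by $g$.
But $c$ is a power of $g$, and $E_i$ has no real embedding.
So infinitely many members of the family are not reductions of any $\bH_i$, a contradiction.
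\end{proof}

\subsection{Further questions}

Our constant $\kappa_d$ is sharp only for $d=2$; for larger $d$ the proof gives $\kappa_d=\exp(-O(d^2\log d))$.
Does Theorem~\ref{thm:main} hold for every $\lambda<1/d$, the threshold in Garland's theorem?

The classification omits the Suzuki and Ree groups, which are not reductions of groups over global fields.
It also gives only necessary conditions for families of unbounded rank, by applying it to their subfamilies of bounded rank.
It would be interesting to know how large the rank must be, compared with the characteristic, for a degree bound that is uniform in both.

Finally, our necessary condition applies to all actions with boundedly many orbits, but the actions we construct are not transitive.
Which of the families in Theorem~\ref{thm:main} can be realized by Cayley complexes?

\end{document}
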